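\documentclass[letterpaper, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\E}{\mathbb{E}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\ip}[2]{\langle #1, #2 \rangle}
\DeclareMathOperator{\Tr}{Tr}

\title[The Anderson model with white noise dispersion]{On diffusion for the Anderson model with white noise dispersion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the Anderson model on $\bbZ^d$ with a hopping amplitude perturbed by a single, spatially uniform white noise:
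\begin{equation*}
 i\,d\psi = (\Delta + V)\psi\,dt + \varepsilon\Delta\psi\circ dW_t.
\end{equation*}
For every dimension, every $\varepsilon\neq0$, and every compactly supported single-site law without atoms, we prove that the motion is diffusive. The rescaled density $\abs{\psi_t}^2$ converges in probability to a nondegenerate Gaussian, with no averaging over the noise or the disorder, and the mean square displacement grows linearly. The same holds when the noise multiplies the potential. When the noiseless model is dynamically localized, we also show that the diffusion constant is of exact order $\varepsilon^2$.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the Anderson model on $\bbZ^d$ driven by one real Brownian motion:
\begin{equation}\label{eqn:main}
 \left\{\begin{array}{l}
 i\,d\psi = H\psi\,dt + B\psi\circ dW_t\\
 \psi(t=0)=\psi_0
 \end{array}\right.
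 \qquad H=h_1\Delta+h_2V,\quad B=b_1\Delta+b_2V.
\end{equation}
Here $\Delta\psi(x)=\sum_{\abs{e}=1}\psi(x+e)$, and $h_j,b_j$ are real constants. The values $V_x$ of the potential are independent with a common law $\mu$, and are independent of $W$. The two cases of most interest are
\begin{equation}\label{eqn:cases}
 H=\Delta+V,\qquad B=\varepsilon\Delta\quad\text{or}\quad B=\varepsilon V.
\end{equation}
The first is a lattice version of the white noise dispersion of fiber optics~\cite{Marty,dBD}. The second describes a fixed disordered landscape whose overall strength fluctuates. Noise was introduced in this way, for a quasi-periodic potential, in the cold atom experiment~\cite{DErrico}, where it was seen to turn localization into diffusion.

In the absence of noise, wave packets stay localized in one dimension and at large disorder~\cite{Anderson,KS,FSp,Aizenman}; see the book~\cite{AW}. Localization survives certain perturbations that are periodic or quasi-periodic in time~\cite{SW,BW}, while perturbations that are random in time are expected to produce diffusion. For potentials that are white in time, the mean square displacement was computed by Ovchinnikov and Erikhman~\cite{OE} and by Madhukar and Post~\cite{MP}; see also~\cite{ALP,HKOS}. Pillet developed a framework for Markovian potentials in~\cite{Pillet}. In that setting Tcheremchantsev obtained diffusive bounds up to logarithms~\cite{Tch}, and Kang and Schenker proved a central limit theorem for the averaged density~\cite{KaS}. The works closest to ours are those of Schenker~\cite{Schenker}, who added a static ergodic potential, and of Fr\"ohlich and Schenker~\cite{FSch}, who treated a Lindblad equation with disorder. Both prove diffusion in the mean, and both study the diffusion constant for weak noise in the localized regime.

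These diffusion theorems concern noise that is spread over infinitely many degrees of freedom, and they rest on a uniform damping of the off-diagonal part of the density matrix. With more degenerate noise the conclusion can change. For example, Hamza, Kang and Schenker found that a spatially periodic noise leads to a superposition of Gaussians~\cite{HKS}. In~\eqref{eqn:main} there is only one degree of freedom for the whole lattice, and there is no uniform damping. To our knowledge, it has been open whether such a noise is enough to make the Anderson model diffusive, even in the mean.

\subsection{Main results}

Throughout, we assume that $\mu$ has compact support and no atoms. This includes the uniform distribution on any interval. Our main result is that one Brownian motion suffices, and that the diffusion can be seen in a single realization.

\begin{theorem}\label{thm:diffusion}
Let $d\geq1$ and $h_1b_2\neq h_2b_1$. There is a deterministic constant $0<D<\infty$ such that, for every deterministic unit vector $\psi_0\in\ell^2(\bbZ^d)$ and every bounded continuous function $\varphi$ on $\bbR^d$,
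\begin{equation}\label{eqn:clt}
 \lim_{t\to\infty}\E\,\Bigl\lvert\sum_x\varphi\Bigl(\frac{x}{\sqrt t}\Bigr)\abs{\psi_t(x)}^2-\int_{\bbR^d}\varphi(y)\frac{e^{-\abs{y}^2/4D}}{(4\pi D)^{d/2}}\,dy\Bigr\rvert=0.
\end{equation}
If $\psi_0$ has finite support, then also
\begin{equation}\label{eqn:msd}
 \lim_{t\to\infty}\E\,\Bigl\lvert\frac1t\sum_x\abs{x}^2\abs{\psi_t(x)}^2-2dD\Bigr\rvert=0.
\end{equation}
\end{theorem}

The hypothesis on the coefficients cannot be dropped. If it fails, then $H$ and $B$ are multiples of one operator $H_0$, and~\eqref{eqn:main} is a time change of the flow of $H_0$, which may be localized.

We also determine the size of $D$ for weak noise.

\begin{theorem}\label{thm:weak}
In either case of~\eqref{eqn:cases}, there is a constant $c>0$ such that $D\geq c\varepsilon^2$ for $0<\varepsilon\leq1$. If the noiseless model satisfies
\begin{equation}\label{eqn:loc}
 \sup_t\E\sum_x\abs{x}^2\abs{(e^{-itH}\delta_0)(x)}^2<\infty,
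\end{equation}
then there is also a constant $C$ such that $D\leq C\varepsilon^2$.
\end{theorem}

Condition~\eqref{eqn:loc} holds when $\mu$ has a bounded density and either $d=1$ or the disorder is large~\cite{KS,Aizenman,AW}. The quadratic law is the one predicted by Ott, Antonsen and Hanson for the noisy kicked rotor~\cite{OAH}, and obtained for nondegenerate noise in~\cite{Schenker}. We do not treat Bernoulli or quasi-periodic potentials, and we do not prove almost sure convergence.

\subsection{Outline of the proof and obstacles}

Averaging over $W$ makes observables evolve with the generator
\begin{equation*}
 \cL A=i[H,A]-\tfrac12[B,[B,A]].
\end{equation*}
The last term damps only the part of $A$ that is nonresonant for $B$. If $B=\varepsilon V$, the entry $A(x,y)$ is damped at the rate $\frac12\varepsilon^2(V_x-V_y)^2$, which can be arbitrarily small. If $B=\varepsilon\Delta$, the current is not damped at all.

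We follow the corrector method of Kipnis and Varadhan~\cite{KV}, in the nonreversible form due to T\'oth~\cite{Toth}. Its hypotheses are usually checked by means of a sector condition~\cite{KLO}, for which we need a substitute. Call a pair of sites resonant if the two values of $V$ are close. The commutator with $\Delta$ expresses an off-diagonal entry of $A$ in terms of entries further along a cone, and long chains of resonant pairs in this cone are rare. This gives a Poincar\'e inequality for the off-diagonal entries, with a random weight. The corrector equation couples the real and imaginary parts of the corrector, and the imaginary part vanishes on the diagonal. The weighted inequality therefore controls it, and this makes a certain energy almost monotone in the resolvent parameter.

A second obstacle is that all parts of the wave function feel the same noise. An averaged central limit theorem would be consistent with a narrow packet whose center performs a Brownian motion. To exclude this, we show that the expectation of any local observable in the state $\psi_t$ is close to a constant at most times. Here we use an entropy production bound for two copies of the particle, in the spirit of~\cite{Spohn,GPV}. It shows that their state becomes invariant under the flows of $\Delta$ and of $V$ separately. We can then combine the dispersion of the first flow with the dephasing of the second.

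Section~\ref{sec:notation} fixes notation. The weighted inequality is proved in Section~\ref{sec:offdiag}, and it is applied to the corrector in Section~\ref{sec:corrector}. Section~\ref{sec:selfav} contains the self-averaging argument. We prove Theorem~\ref{thm:diffusion} in Section~\ref{sec:diffusion} and Theorem~\ref{thm:weak} in Section~\ref{sec:weak}.

\section{Notation and Preliminaries}\label{sec:notation}

We write $\E$ for the full expectation and $\E_W$ for the expectation over $W$ alone. The norm of $\ell^2(\bbZ^d)$ is $\norm{\cdot}$, and $\abs{\cdot}_1$ is the $\ell^1$ length of a lattice vector. Until the end of Section~\ref{sec:diffusion}, $\psi_0$ is a fixed unit vector of finite support. We also fix $k\in\bbR^d$ and let $X$ be multiplication by $k\cdot x$. Implicit constants may depend on $d$, $\mu$, $h_j$, $b_j$, $k$ and $\psi_0$.

We use the standard formalism of covariant operators~\cite{BES}. A kernel $A(x,y)=A(x,y;V)$ is \emph{covariant} if
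\begin{equation*}
 A(x+z,y+z;V)=A(x,y;V_{\cdot+z})\qquad\text{for all }z\in\bbZ^d.
\end{equation*}
Let $\cH$ be the Hilbert space of covariant kernels with
\begin{equation}\label{eqn:norm}
 \norm{A}_2^2:=\sum_y\E\abs{A(0,y)}^2=\sum_y\E\abs{A(y,0)}^2<\infty.
\end{equation}
The two sums agree by stationarity. Set $\tau(A)=\E A(0,0)=\ip{1}{A}$. Let $\cM\subset\cH$ be the algebra of covariant kernels whose operator norm on $\ell^2(\bbZ^d)$ has a finite essential supremum $\norm{A}_\infty$. By~\eqref{eqn:norm},
\begin{equation}\label{eqn:module}
 \norm{CA}_2,\ \norm{AC}_2\leq\norm{C}_\infty\norm{A}_2\qquad(A,C\in\cM).
\end{equation}
We say that $A\in\cM$ is \emph{local} if, for some $R$, the entry $A(x,y)$ vanishes when $\abs{x-y}_1>R$ and depends only on the $V_z$ with $\abs{z-x}_1\leq R$. Local operators are dense in $\cH$.

For a real linear combination $C$ of $\Delta$ and $V$, write $\partial_CA=i[C,A]$. In particular,
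\begin{align}
 \partial_\Delta A(x,y)&=i\sum_{\abs{e}=1}\bigl(A(x+e,y)-A(x,y+e)\bigr),\label{eqn:dDelta}\\
 \partial_VA(x,y)&=i(V_x-V_y)A(x,y).\label{eqn:dV}
\end{align}
These operators are bounded and skew-adjoint on $\cH$. Since $h_1b_2\neq h_2b_1$, each of them is a linear combination of $\partial_H$ and $\partial_B$. In this notation $\cL=\partial_H+\frac12\partial_B^2$.

The operator $X$ does not belong to $\cH$, but its commutators do. The current $J=\partial_\Delta X$ has the kernel $ik\cdot(y-x)\one_{\abs{x-y}=1}$, and
\begin{equation}\label{eqn:J}
 \partial_HX=h_1J,\qquad\partial_BX=b_1J,\qquad\partial_\Delta J=0,\qquad\norm{J}_2^2=2\abs{k}^2.
\end{equation}
Thus $\cL X=h_1J+\frac12b_1\partial_BJ$ is local and self-adjoint.

The solution of~\eqref{eqn:main} is $\psi_t=U_t\psi_0$, where $U_t=e^{-iW_tB}\widetilde U_t$ and $\widetilde U_t$ solves the ordinary differential equation
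\begin{equation*}
 i\frac{d}{dt}\widetilde U_t=e^{iW_tB}He^{-iW_tB}\widetilde U_t,\qquad\widetilde U_0=1.
\end{equation*}
For each path $W$, the operator $U_t$ is a unitary element of $\cM$. For any bounded operator $A$, possibly depending on $V$, It\^o's formula gives
\begin{equation}\label{eqn:ito}
 U_t^*AU_t=A+\int_0^tU_s^*(\cL A)U_s\,ds+\int_0^tU_s^*(\partial_BA)U_s\,dW_s.
\end{equation}
Hence $e^{t\cL}A=\E_WU_t^*AU_t$, and $e^{t\cL}$ is a contraction for $\norm{\cdot}_\infty$.

Formula~\eqref{eqn:ito} remains valid for $A=X$ on vectors of finite support. To see this, apply it to $X_n=\max(-n,\min(X,n))$, and note that the operators $\partial_\Delta X_n$ are uniformly bounded and converge strongly to $J$. In particular,
\begin{equation}\label{eqn:ballistic}
 \E_W\sum_x\abs{x}^2\abs{\psi_t(x)}^2\lesssim1+t^2
\end{equation}
uniformly in $V$.

The following lemma converts estimates in $\cH$ into estimates along the solution.

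\begin{lemma}\label{lem:stationary}
For $A\in\cM$ and $t\geq0$, we have $\E\norm{AU_t\delta_0}^2=\norm{A}_2^2$ and $\E\norm{A\psi_t}^2\lesssim\norm{A}_2^2$.
\end{lemma}
\begin{proof}
For fixed $W$, apply~\eqref{eqn:norm} to $AU_t$. This gives
\begin{equation*}
 \E\norm{AU_t\delta_0}^2=\E\norm{U_t^*A^*\delta_0}^2=\norm{A}_2^2.
\end{equation*}
The same holds for every $\delta_z$ by stationarity, and $\psi_0$ is a finite combination of these vectors.
\end{proof}

\section{Off-diagonal estimates}\label{sec:offdiag}

In this section we bound the off-diagonal entries of a kernel by its two commutators. We will solve~\eqref{eqn:dDelta} for an extreme entry, a device familiar from the study of the density of states of difference operators~\cite{DS}.

\begin{prop}\label{prop:poincare}
For each $1\leq r<\infty$ there is a covariant kernel $w\geq1$ with $\E w(x,y)^r\leq2$ for all $x,y$, such that
\begin{equation}\label{eqn:poincare}
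 \norm{\one_{x\neq y}\,A/w}_2\lesssim_r\norm{\partial_HA}_2+\norm{\partial_BA}_2\qquad\text{for all }A\in\cH.
\end{equation}
Products and quotients involving $w$ are taken entrywise.
\end{prop}
\begin{proof}
Let $\Gamma=16d$. Since $\mu$ has no atoms, we can choose $\alpha>0$ so small that
\begin{equation*}
 \beta:=\sup_{v\in\bbR}\mu([v-\alpha,v+\alpha])\leq\frac{1}{8d\,\Gamma^r}.
\end{equation*}
Call the pair $(x,y)$ \emph{resonant} if $\abs{V_x-V_y}\leq\alpha$.

Fix a unit lattice vector $e$, and let $P_e=\{(x,y):e\cdot(x-y)\geq1\}$. The \emph{children} of $z=(x,y)\in P_e$ are the $4d-1$ pairs
\begin{equation*}
 (x+e+e',y)\quad(\abs{e'}=1,\ e'\neq-e),\qquad(x+e,y+e')\quad(\abs{e'}=1).
\end{equation*}
They lie in $P_e$, at $\ell^1$ distance $2$ from $z$. Evaluating~\eqref{eqn:dDelta} at $(x+e,y)$ gives
\begin{equation}\label{eqn:recursion}
 \abs{A(z)}\leq\abs{\partial_\Delta A(x+e,y)}+\sum_{z'\text{ a child of }z}\abs{A(z')}.
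\end{equation}
A \emph{chain} of length $j$ from $z$ is a sequence $z_1=z,z_2,\dots,z_j$ in which each pair is a child of the preceding one. Let $n(z)$ be the greatest length of a chain from $z$ consisting entirely of resonant pairs, with $n(z)=0$ if $z$ is not resonant.

We first estimate $n(z)$. Along a chain $z_l=(x_l,y_l)$, the height $e\cdot x_l$ is strictly increasing, and $e\cdot y_l<e\cdot x_l$. Condition on the potential at all heights below $e\cdot x_l$. This determines $V_{y_l}$, and it determines whether $z_1,\dots,z_{l-1}$ are resonant. The conditional probability that $z_l$ is resonant is at most $\beta$. A given chain of length $j$ is therefore entirely resonant with probability at most $\beta^j$, and
\begin{equation*}
 \Pr(n(z)\geq j)\leq(4d\beta)^j,\qquad\E\,\Gamma^{rn(z)}\leq\sum_{j\geq0}(4d\beta\,\Gamma^r)^j\leq2.
\end{equation*}

Next, put
\begin{equation*}
 g=\abs{\partial_\Delta A}+\alpha^{-1}\abs{\partial_VA},\qquad g^*(z)=\sup_{z'\in\bbZ^{2d}}2^{-\abs{z-z'}_1}g(z'),
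\end{equation*}
where absolute values are entrywise. We claim that
\begin{equation}\label{eqn:pointwise}
 \abs{A(z)}\leq\Gamma^{n(z)}g^*(z)\qquad(z\in P_e).
\end{equation}
If $n(z)=0$, this follows from~\eqref{eqn:dV}. Otherwise every child $z'$ satisfies $n(z')\leq n(z)-1$ and $g^*(z')\leq4g^*(z)$. By~\eqref{eqn:recursion} and induction,
\begin{equation*}
 \abs{A(z)}\leq\bigl(2+4(4d-1)\Gamma^{n(z)-1}\bigr)g^*(z)\leq\Gamma^{n(z)}g^*(z),
\end{equation*}
which proves the claim.

For $x\neq y$, choose $e$ depending only on $x-y$ so that $(x,y)\in P_e$, and set $w(x,y)=\Gamma^{n(x,y)}$. Set $w=1$ on the diagonal. Since $g$ is covariant, its translates in $\bbZ^{2d}$ all have the same norm in $\cH$. Thus
\begin{equation*}
 \norm{g^*}_2^2\leq\sum_{\zeta\in\bbZ^{2d}}4^{-\abs{\zeta}_1}\norm{g}_2^2\lesssim_r\norm{\partial_HA}_2^2+\norm{\partial_BA}_2^2,
\end{equation*}
and~\eqref{eqn:poincare} follows from~\eqref{eqn:pointwise}.
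\end{proof}

From now on, $w$ is the weight corresponding to $r=4d+20$.

\section{Corrector estimates}\label{sec:corrector}

For $0<\lambda\leq1$, define
\begin{equation*}
 u_\lambda=\int_0^\infty e^{-\lambda t}e^{t\cL}(\cL X)\,dt,\qquad Y_\lambda=X+u_\lambda,\qquad Z_\lambda=\partial_BY_\lambda.
\end{equation*}
We drop the subscript when $\lambda$ is fixed. Both $u$ and $Z$ are self-adjoint elements of $\cM$. We have $\norm{u}_\infty\lesssim\lambda^{-1}$ and $\tau(Z)=0$, and
\begin{equation}\label{eqn:resolvent}
 \lambda u=\cL Y=\partial_HY+\tfrac12\partial_BZ.
\end{equation}

The self-adjoint kernels in $\cH$ form a real Hilbert space. It is the orthogonal sum of the real symmetric kernels and the purely imaginary antisymmetric kernels, and $\partial_H$ and $\partial_B$ exchange the two summands. Write $u=p+q$ with $p$ real and $q$ imaginary, and put $P=X+p$. Since $J$ is imaginary, equation~\eqref{eqn:resolvent} splits as
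\begin{align}
 \lambda p&=\partial_Hq+\tfrac12\partial_B^2P,\label{eqn:even}\\
 \lambda q&=\partial_HP+\tfrac12\partial_B^2q.\label{eqn:odd}
\end{align}
The decomposition $Z=\partial_BP+\partial_Bq$ is orthogonal, and $q$ vanishes on the diagonal.

\begin{lemma}\label{lem:bounds}
Uniformly for $0<\lambda\leq1$, we have
\begin{equation*}
 \lambda^{1/2}\norm{u}_2+\norm{Z}_2+\norm{q/w}_2\lesssim1,\qquad\norm{wq}_2\lesssim\lambda^{-1/2}.
\end{equation*}
\end{lemma}
\begin{proof}
By~\eqref{eqn:even}, $\norm{\partial_Hq}_2\lesssim\lambda\norm{u}_2+\norm{Z}_2$. Also $\norm{\partial_Bq}_2\leq\norm{Z}_2$. Proposition~\ref{prop:poincare} therefore gives
\begin{equation}\label{eqn:q-over-w}
 \norm{q/w}_2\lesssim\lambda\norm{u}_2+\norm{Z}_2.
\end{equation}
Pair~\eqref{eqn:resolvent} with $u$, and use $\partial_Bu=Z-b_1J$. We obtain
\begin{equation*}
 \lambda\norm{u}_2^2+\tfrac12\norm{Z}_2^2=h_1\ip{q}{J}+\tfrac12b_1\ip{J}{Z}\lesssim\norm{wJ}_2\norm{q/w}_2+\norm{Z}_2.
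\end{equation*}
Since $\norm{wJ}_2\lesssim1$, this and~\eqref{eqn:q-over-w} prove the first assertion.

For the second, we need some decay away from the diagonal. Let $T$ multiply kernels entrywise by $e^{\gamma\min(\abs{x-y}_1,n)}$, where $0<\gamma\leq1$. By~\eqref{eqn:dDelta} and~\eqref{eqn:dV}, the operator $T\cL T^{-1}-\cL$ has norm $O(\gamma)$ on $\cH$, uniformly in $n$. We also have $\operatorname{Re}\ip{A}{(\lambda-\cL)A}\geq\lambda\norm{A}_2^2$. Taking $\gamma=c\lambda$ with $c$ small, we deduce that $\norm{Tu}_2\leq2\lambda^{-1}\norm{T\cL X}_2$. Letting $n\to\infty$ gives
\begin{equation}\label{eqn:decay}
 \sum_ye^{2c\lambda\abs{y}_1}\E\abs{q(0,y)}^2\lesssim\lambda^{-2}.
\end{equation}

The entries with $w\leq\lambda^{-1/4}$ contribute at most $\lambda^{-1}\norm{q/w}_2^2\lesssim\lambda^{-1}$ to $\norm{wq}_2^2$. For the others we use $\abs{q(0,y)}\leq\norm{u}_\infty\lesssim\lambda^{-1}$, followed by Cauchy--Schwarz and~\eqref{eqn:decay}:
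\begin{align*}
 \sum_y\E\bigl(w^2\abs{q}^2\one_{w>\lambda^{-1/4}}\bigr)(0,y)
 &\lesssim\lambda^{-2}\Bigl(\sum_ye^{-2c\lambda\abs{y}_1}\,\E\bigl(w^4\one_{w>\lambda^{-1/4}}\bigr)(0,y)\Bigr)^{1/2}\\
 &\lesssim\lambda^{-2}\lambda^{-d/2}\lambda^{(r-4)/8}=1.\qedhere
\end{align*}
\end{proof}

We can now verify the two conditions required by the corrector method.

\begin{prop}\label{prop:corrector}
As $\lambda\to0$, we have $\lambda\norm{u_\lambda}_2^2\to0$, and $Z_\lambda$ converges in $\cH$.
\end{prop}
\begin{proof}
Let $0<\lambda'<\lambda\leq1$, and mark the objects associated with $\lambda'$ by primes. Pairing the primed version of~\eqref{eqn:even} with $p-p'=P-P'$ gives
\begin{equation*}
 \lambda'\ip{p'}{p-p'}=-\ip{q'}{\partial_H(P-P')}-\tfrac12\ip{\partial_BP'}{\partial_B(P-P')}.
\end{equation*}
By~\eqref{eqn:odd}, $\partial_H(P-P')=\lambda q-\lambda'q'-\frac12\partial_B^2(q-q')$. Substituting this, we find
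\begin{equation*}
 \lambda'\ip{p'}{p-p'}+\tfrac12\ip{Z'}{Z-Z'}=-\ip{q'}{\lambda q-\lambda'q'}.
\end{equation*}
By Lemma~\ref{lem:bounds}, the right side is bounded in absolute value by
\begin{equation*}
 \norm{q'/w}_2\bigl(\lambda\norm{wq}_2+\lambda'\norm{wq'}_2\bigr)\lesssim\lambda^{1/2}.
\end{equation*}
Consequently, the energy $\mathcal{E}(\lambda)=\lambda\norm{p}_2^2+\frac12\norm{Z}_2^2$ satisfies
\begin{equation}\label{eqn:monotone}
\begin{split}
 \mathcal{E}(\lambda)-\mathcal{E}(\lambda')={}&(\lambda-\lambda')\norm{p}_2^2+\lambda'\norm{p-p'}_2^2\\
 &+\tfrac12\norm{Z-Z'}_2^2+O(\lambda^{1/2}),
\end{split}
\end{equation}
uniformly in $\lambda'<\lambda$. In particular $\mathcal{E}(\lambda')\leq\mathcal{E}(\lambda)+O(\lambda^{1/2})$, so the bounded function $\mathcal{E}$ has a limit at $0$.

It now follows from~\eqref{eqn:monotone} that $Z_\lambda$ is Cauchy. Taking $\lambda'=\lambda/2$ shows that $\lambda\norm{p}_2^2\to0$. Finally, $\lambda\norm{q}_2^2\leq\lambda\norm{q/w}_2\norm{wq}_2\lesssim\lambda^{1/2}$.
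\end{proof}

Set $\sigma=\sigma(k)=\lim_{\lambda\to0}\norm{Z_\lambda}_2$. This quantity determines the diffusion constant.

\begin{lemma}\label{lem:D}
There is a constant $0<D<\infty$ such that, for every $k$,
\begin{equation*}
 \lim_{t\to\infty}\frac1t\,\E\norm{XU_t\delta_0}^2=\sigma(k)^2=2D\abs{k}^2.
\end{equation*}
\end{lemma}
\begin{proof}
Apply~\eqref{eqn:ito} to $Y$, and use~\eqref{eqn:resolvent} and $X\delta_0=0$:
\begin{equation*}
 U_t^*XU_t\delta_0=\int_0^tU_s^*ZU_s\delta_0\,dW_s+u\delta_0-U_t^*uU_t\delta_0+\lambda\int_0^tU_s^*uU_s\delta_0\,ds.
\end{equation*}
Lemma~\ref{lem:stationary} and It\^o's isometry give
\begin{equation*}
 \Bigl\lvert\bigl(\E\norm{XU_t\delta_0}^2\bigr)^{1/2}-t^{1/2}\norm{Z}_2\Bigr\rvert\leq(2+\lambda t)\norm{u}_2.
\end{equation*}
Taking $\lambda=1/t$ proves the first equality. It follows that $\sigma(k)^2$ is a quadratic form in $k$, invariant under permutations and sign changes of the coordinates. It therefore equals $2D\abs{k}^2$ for some finite $D\geq0$.

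To see that $D>0$, write $\Delta=c_1H+c_2B$. By~\eqref{eqn:J} and skew-adjointness, $\ip{J}{\partial_\Delta Y}=\norm{J}_2^2$. On the other hand,~\eqref{eqn:resolvent} gives
\begin{equation*}
 \partial_\Delta Y=c_1\bigl(\lambda u-\tfrac12\partial_BZ\bigr)+c_2Z.
\end{equation*}
Letting $\lambda\to0$, we conclude that
\begin{equation}\label{eqn:lower}
 \sqrt2\,\abs{k}=\norm{J}_2\leq\bigl(\abs{c_1}\norm{B}_\infty+\abs{c_2}\bigr)\sigma.
\end{equation}
Hence $\sigma>0$ for $k\neq0$.
\end{proof}

\section{Self-averaging}\label{sec:selfav}

For $A\in\cM$ and $0<\eta\leq1$, define the seminorms
\begin{equation*}
 N_\eta(A)=\Bigl(\eta^2\int_0^{\eta^{-2}}\E\,\abs{\ip{\psi_s}{e^{i\eta X}A\psi_s}}^2\,ds\Bigr)^{1/2},\qquad N(A)=\limsup_{\eta\to0}N_\eta(A).
\end{equation*}
Lemma~\ref{lem:stationary} shows that
\begin{equation}\label{eqn:N-bound}
 N_\eta(A)\lesssim\norm{A}_2.
\end{equation}
The aim of this section is to prove the following result.

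\begin{prop}\label{prop:selfav}
If $A\in\cM$ and $\tau(A)=0$, then $N(A)=0$.
\end{prop}

Since $N_\eta(A)^2$ is quartic in $\psi$, it is determined by the state of two copies of the particle. Let $\rho_s$ be the expectation over $W$ of the orthogonal projection onto $\psi_s\otimes\psi_s$, and put $\bar\rho_T=T^{-1}\int_0^T\rho_s\,ds$. Write $C^{(2)}=C\otimes1+1\otimes C$. We denote the trace norm by $\norm{\cdot}_{\mathrm{tr}}$ and the Hilbert--Schmidt norm by $\norm{\cdot}_{\mathrm{HS}}$.

\begin{lemma}\label{lem:invariance}
Let $S_t$ be either $e^{it\Delta}$ or $e^{itV}$. For every $A\in\cM$,
\begin{equation*}
 N_\eta(S_tAS_t^*)^2-N_\eta(A)^2\longrightarrow0\qquad\text{as }\eta\to0,
\end{equation*}
locally uniformly in $t$. In particular, $N(S_tAS_t^*)=N(A)$.
\end{lemma}
\begin{proof}
Let $T=\eta^{-2}\geq2$. We first show that, uniformly in $V$,
\begin{equation}\label{eqn:commute}
 \norm{[\Delta^{(2)},\bar\rho_T]}_{\mathrm{tr}}+\norm{[V^{(2)},\bar\rho_T]}_{\mathrm{tr}}\lesssim\Bigl(\frac{\log T}{T}\Bigr)^{1/2}.
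\end{equation}
The vector $\psi_s\otimes\psi_s$ solves~\eqref{eqn:main} with $H^{(2)}$ and $B^{(2)}$ in place of $H$ and $B$. Thus, in trace norm,
\begin{equation}\label{eqn:lindblad}
 \frac{d}{ds}\rho_s=-i[H^{(2)},\rho_s]-\tfrac12[B^{(2)},[B^{(2)},\rho_s]].
\end{equation}
Set $\kappa=T^{-4d-2}$, and define
\begin{equation*}
 F(v)=\int_0^v\log(1+v'/\kappa)\,dv',\qquad\chi_s=(\rho_s+\kappa)^{1/2}-\kappa^{1/2}.
\end{equation*}
In an orthonormal eigenbasis of $\rho_s$, with eigenvalues $v_j$, equation~\eqref{eqn:lindblad} gives
\begin{align*}
 \frac{d}{ds}\Tr F(\rho_s)&=\Tr\Bigl(F'(\rho_s)\frac{d\rho_s}{ds}\Bigr)
 =-\frac12\sum_{j,l}\abs{B^{(2)}_{jl}}^2(v_j-v_l)\log\frac{v_j+\kappa}{v_l+\kappa}\\
 &\leq-2\norm{[B^{(2)},\chi_s]}_{\mathrm{HS}}^2.
\end{align*}
The first equality is justified by approximating $F$ in $C^1([0,1])$ by polynomials vanishing at $0$. The last step uses $(a-b)\log(a/b)\geq4(\sqrt a-\sqrt b)^2$. Since $0\leq\Tr F(\rho_s)\leq\log(1+1/\kappa)$, we obtain
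\begin{equation}\label{eqn:production}
 \int_0^T\norm{[B^{(2)},\chi_s]}_{\mathrm{HS}}^2\,ds\lesssim\log T.
\end{equation}

We have $\chi_s\geq0$ and $\rho_s=\chi_s^2+2\kappa^{1/2}\chi_s$. Hence $\norm{\chi_s}_{\mathrm{HS}}\leq1$ and $\kappa^{1/2}\chi_s\leq\rho_s$. Let $\Pi$ be the projection onto the sites of $\bbZ^{2d}$ within distance $T^2$ of the origin. For $s\leq T$, estimate~\eqref{eqn:ballistic} gives
\begin{equation*}
 \kappa^{1/2}\Tr\chi_s\leq(\kappa\operatorname{rank}\Pi)^{1/2}+\Tr\bigl((1-\Pi)\rho_s\bigr)\lesssim T^{-1}.
\end{equation*}
It follows that
\begin{equation*}
 \norm{[B^{(2)},\rho_s]}_{\mathrm{tr}}\lesssim\norm{[B^{(2)},\chi_s]}_{\mathrm{HS}}+T^{-1}.
\end{equation*}
By~\eqref{eqn:production} and Cauchy--Schwarz, $\norm{[B^{(2)},\bar\rho_T]}_{\mathrm{tr}}\lesssim(T^{-1}\log T)^{1/2}$. Averaging~\eqref{eqn:lindblad} over $[0,T]$ then gives the same bound for $[H^{(2)},\bar\rho_T]$. This proves~\eqref{eqn:commute}.

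Now put $C=e^{i\eta X}A$, so that
\begin{equation*}
 N_\eta(A)^2=\E\Tr\bigl(\bar\rho_T(C^*\otimes C)\bigr).
\end{equation*}
By~\eqref{eqn:commute}, conjugation by $S_t\otimes S_t$ changes $\bar\rho_T$ by $\abs{t}\,o(1)$ in trace norm. We may therefore replace $C$ by $S_tCS_t^*$ in this formula, with error $o(1)$. Since $\norm{[\Delta,e^{i\eta X}]}\lesssim\eta$ and $[V,e^{i\eta X}]=0$, the operator $S_tCS_t^*$ differs from $e^{i\eta X}S_tAS_t^*$ by $O(\abs{t}\eta\norm{A}_\infty)$ in norm. The lemma follows.
\end{proof}

Invariance under the flow of $V$ allows us to replace the sum in~\eqref{eqn:norm} by a supremum.

\begin{lemma}\label{lem:dephasing}
For $A\in\cM$, we have $N(A)^2\lesssim\E\sup_y\abs{A(0,y)}^2$, with a constant independent of $A$.
\end{lemma}
\begin{proof}
Both sides are continuous for $\norm{\cdot}_2$, so we may assume that $A$ is local, with range $R$. Let $a(x)=\sup_y\abs{A(x,y)}$ and $C_t=e^{i\eta X}e^{itV}Ae^{-itV}$, and let $\psi$ be any unit vector.

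Partition $\bbZ^d$ into a grid of cubes $Q$ of side $n$. Put $\psi_Q=\one_Q\psi$ and $m_Q=\norm{\psi_Q}^2$, and let $\Lambda$ be the set of sites within distance $R$ of a cube other than their own. The entries of $C_t$ joining different cubes form an operator of norm $O_A(1)$ that acts only on $\one_\Lambda\psi$. Since $\sum_Qm_Q=1$, Cauchy--Schwarz gives
\begin{equation}\label{eqn:blocks}
 \abs{\ip{\psi}{C_t\psi}}^2\leq2\sum_{Q:\,m_Q>0}\frac{\abs{\ip{\psi_Q}{C_t\psi_Q}}^2}{m_Q}+O_A\bigl(\norm{\one_\Lambda\psi}^2\bigr).
\end{equation}

As a function of $t$, the quantity $\ip{\psi_Q}{C_t\psi_Q}$ is a trigonometric sum. Its frequencies are $0$ and the numbers $V_x-V_y$ with $x\neq y$ in $Q$. These are almost surely distinct, because $\mu$ has no atoms. Each coefficient is at most $\norm{A}_\infty m_Q$ in absolute value, and the sum of their squared absolute values is at most
\begin{align*}
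 \Bigl(\sum_{x\in Q}a(x)\abs{\psi(x)}^2\Bigr)^2&+\sum_{x,y\in Q}a(x)^2\abs{\psi(x)}^2\abs{\psi(y)}^2\\
 &\leq2m_Q\sum_{x\in Q}a(x)^2\abs{\psi(x)}^2.
\end{align*}
Expanding the square, we find
\begin{equation*}
 \frac1L\int_0^L\abs{\ip{\psi_Q}{C_t\psi_Q}}^2\,dt\leq2m_Q\sum_{x\in Q}a(x)^2\abs{\psi(x)}^2+m_Q^2\,\omega_L(Q),
\end{equation*}
where
\begin{equation*}
 \omega_L(Q)=\norm{A}_\infty^2\sum_{\nu\neq\nu'}\min\Bigl(1,\frac{2}{L\abs{\nu-\nu'}}\Bigr)
\end{equation*}
and the sum runs over pairs of frequencies. Let $\omega_L(x)$ be the maximum of $\omega_L(Q)$ over all cubes of side $n$ containing $x$. This is a bounded stationary field. For fixed $n$, dominated convergence gives $\E\,\omega_L(0)\to0$ as $L\to\infty$.

Average~\eqref{eqn:blocks} over $t\in[0,L]$ and over the $n^d$ translates of the grid. Each site belongs to $\Lambda$ for a fraction $O(R/n)$ of the translates, so
\begin{equation*}
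 \frac1L\int_0^L\abs{\ip{\psi}{C_t\psi}}^2\,dt\leq\sum_x\bigl(4a(x)^2+2\omega_L(x)\bigr)\abs{\psi(x)}^2+O_A(n^{-1}).
\end{equation*}
Take $\psi=\psi_s$, take expectations, and average over $0\leq s\leq\eta^{-2}$. On the left we use Lemma~\ref{lem:invariance}. On the right we apply Lemma~\ref{lem:stationary} to the multiplication operators $a$ and $\omega_L^{1/2}$. Letting $\eta\to0$ gives
\begin{equation*}
 N(A)^2\lesssim\E\,a(0)^2+\E\,\omega_L(0)+O_A(n^{-1}).
\end{equation*}
We conclude by letting $L\to\infty$ and then $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:selfav}]
By~\eqref{eqn:N-bound}, it suffices to treat local operators $A$ with $\tau(A)=0$.

Suppose first that every entry of $A$ has mean zero. Let $K_t(x)=\ip{\delta_0}{e^{it\Delta}\delta_x}$. Then $\norm{K_t}_{\ell^2}=1$, and van der Corput's lemma in each coordinate gives $\norm{K_t}_{\ell^\infty}\lesssim\abs{t}^{-d/3}$. The operator $A_t=e^{it\Delta}Ae^{-it\Delta}$ has entries
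\begin{equation*}
 A_t(0,y)=\sum_xK_t(x)\sum_{\abs{x'-x}_1\leq R}A(x,x')\overline{K_t(x'-y)}.
\end{equation*}
The term indexed by $x$ has mean zero and is bounded by $\norm{A}_\infty c_{x,y}$, where
\begin{equation*}
 c_{x,y}=\abs{K_t(x)}\sum_{\abs{x'-x}_1\leq R}\abs{K_t(x'-y)}.
\end{equation*}
Terms whose indices lie in one coset of $(2R+1)\bbZ^d$ are independent. Expanding the fourth moment on each coset, we obtain
\begin{equation*}
 \sum_y\E\abs{A_t(0,y)}^4\lesssim_A\sum_y\Bigl(\sum_xc_{x,y}^2\Bigr)^2\lesssim_A\norm{K_t}_{\ell^\infty}^2\sum_{x,y}c_{x,y}^2\lesssim_A\norm{K_t}_{\ell^\infty}^2.
\end{equation*}
Hence $\E\sup_y\abs{A_t(0,y)}^2\to0$ as $t\to\infty$. By Lemmas~\ref{lem:invariance} and~\ref{lem:dephasing}, $N(A)=N(A_t)\to0$, so $N(A)=0$.

In general, let $A^\circ$ have the kernel $\E A(x,y)$. The first case applies to $A-A^\circ$, so $N(A)=N(A^\circ)$. The diagonal of $A^\circ$ vanishes because $\tau(A)=0$. The local operator $e^{itV}A^\circ e^{-itV}$ therefore has entrywise mean $\abs{\widehat\mu(t)}^2A^\circ$, where $\widehat\mu(t)=\E e^{itV_0}$. Using Lemma~\ref{lem:invariance} and the first case again, we find
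\begin{equation*}
 N(A^\circ)=N(e^{itV}A^\circ e^{-itV})=\abs{\widehat\mu(t)}^2N(A^\circ).
\end{equation*}
Since $\abs{\widehat\mu(t)}<1$ for some $t$, this forces $N(A^\circ)=0$.
\end{proof}

\section{Diffusion}\label{sec:diffusion}

We now combine Propositions~\ref{prop:corrector} and~\ref{prop:selfav} to identify the limit of the characteristic function.

\begin{prop}\label{prop:characteristic}
For every $k\in\bbR^d$,
\begin{equation*}
 \lim_{t\to\infty}\E\,\bigl\lvert\ip{\psi_t}{e^{iX/\sqrt t}\psi_t}-e^{-D\abs{k}^2}\bigr\rvert=0.
\end{equation*}
\end{prop}
\begin{proof}
Let $\eta\to0$ and take $\lambda=\eta^2$. By Proposition~\ref{prop:corrector}, $\eta\norm{u}_2\to0$. The operator $Y=X+u$ is self-adjoint on the domain of $X$. Put
\begin{equation*}
 \Phi_\theta=e^{i\theta Y},\qquad G_\theta=e^{-i\theta X}\Phi_\theta,\qquad\alpha_\theta(A)=e^{-i\theta X}Ae^{i\theta X}.
\end{equation*}
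The maps $\alpha_\theta$ multiply the entries of a kernel by phases. They preserve $\norm{\cdot}_\infty$ and form a strongly continuous group of isometries of $\cH$. Since $\frac{d}{d\theta}G_\theta=i\alpha_\theta(u)G_\theta$, the unitary $G_\theta$ belongs to $\cM$, and
\begin{equation}\label{eqn:G}
 \sup_{\abs{\theta}\leq\eta}\norm{G_\theta-1}_2\leq\eta\norm{u}_2\longrightarrow0.
\end{equation}
By Lemma~\ref{lem:stationary} and~\eqref{eqn:module}, for $A\in\cM$ and all real $\theta$ we also have
\begin{equation}\label{eqn:twisted}
 \E\norm{A\Phi_\theta\psi_s}^2=\E\norm{\alpha_\theta(A)G_\theta\psi_s}^2\lesssim\norm{A}_2^2.
\end{equation}

The operators $H$ and $B$ preserve the domain of $Y$ and have bounded commutators with it. For $C=H$ or $B$, Duhamel's formula therefore gives
\begin{equation*}
 \partial_C\Phi_\eta=i\int_0^\eta\Phi_\theta(\partial_CY)\Phi_{\eta-\theta}\,d\theta.
\end{equation*}
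We apply this formula twice to compute $\partial_B^2\Phi_\eta$, and use $\cL Y=\lambda u$. Then~\eqref{eqn:ito} becomes
\begin{equation}\label{eqn:three}
 \ip{\psi_t}{\Phi_\eta\psi_t}=\ip{\psi_0}{\Phi_\eta\psi_0}+\mathrm{I}+\mathrm{II}+\mathrm{III},
\end{equation}
where
\begin{align*}
 \mathrm{I}&=i\lambda\int_0^t\int_0^\eta\ip{\psi_s}{\Phi_\theta u\Phi_{\eta-\theta}\psi_s}\,d\theta\,ds,\\
 \mathrm{II}&=i\int_0^t\int_0^\eta\ip{\psi_s}{\Phi_\theta Z\Phi_{\eta-\theta}\psi_s}\,d\theta\,dW_s,\\
 \mathrm{III}&=-\int_0^t\int_{\Sigma}\ip{\psi_s}{\Phi_{\theta_1}Z\Phi_{\theta_2}Z\Phi_{\theta_3}\psi_s}\,d\theta_1\,d\theta_2\,ds.
\end{align*}
Here $\theta_3=\eta-\theta_1-\theta_2$, and $\Sigma=\{\theta_1,\theta_2,\theta_3\geq0\}$ has area $\eta^2/2$. All estimates below are uniform for $0\leq t\leq\eta^{-2}$.

For the first term,~\eqref{eqn:twisted} gives $\E\abs{\mathrm{I}}\lesssim\eta\norm{u}_2\to0$.

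For the other two, fix $0<\gamma<1$. By Proposition~\ref{prop:corrector}, there is a fixed $\lambda_*$ such that $Z_*=Z_{\lambda_*}$ satisfies $\norm{Z_\lambda-Z_*}_2\leq\gamma$ for all $\lambda\leq\lambda_*$. We have
\begin{equation*}
 e^{-i\eta X}\Phi_\theta Z\Phi_{\eta-\theta}=\alpha_{\eta-\theta}(G_\theta Z)\,G_{\eta-\theta}.
\end{equation*}
Since $Z_*$ is a fixed bounded operator,~\eqref{eqn:module} and~\eqref{eqn:G} show that the right side is within $\gamma+o(1)$ of $Z_*$ in $\cH$. It\^o's isometry,~\eqref{eqn:N-bound} and Proposition~\ref{prop:selfav} now give
\begin{equation*}
 \bigl(\E\abs{\mathrm{II}}^2\bigr)^{1/2}\lesssim N_\eta(Z_*)+\gamma+o(1)=\gamma+o(1).
\end{equation*}

The integrand of $\mathrm{III}$ equals $\ip{Z\Phi_{-\theta_1}\psi_s}{\Phi_{\theta_2}Z\Phi_{\theta_3}\psi_s}$. By~\eqref{eqn:twisted} and Cauchy--Schwarz, replacing both factors $Z$ by $Z_*$ changes $\mathrm{III}$ by $O(\gamma)$ in $L^1$. After this replacement, we write
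\begin{equation*}
 e^{-i\eta X}\Phi_{\theta_1}Z_*\Phi_{\theta_2}Z_*\Phi_{\theta_3}=\alpha_{\theta_2+\theta_3}(G_{\theta_1}Z_*)\,\alpha_{\theta_3}(G_{\theta_2}Z_*)\,G_{\theta_3}.
\end{equation*}
The three factors on the right are bounded in $\cM$ and converge in $\cH$ to $Z_*$, $Z_*$ and $1$, uniformly on $\Sigma$. Their product thus converges to $Z_*^2$ in $\cH$. Proposition~\ref{prop:selfav} allows us to replace $Z_*^2$ by the constant $\tau(Z_*^2)=\norm{Z_*}_2^2=\sigma^2+O(\gamma)$. Hence
\begin{equation*}
 \E\,\Bigl\lvert\mathrm{III}+\frac{\sigma^2\eta^2}{2}\int_0^t\ip{\psi_s}{e^{i\eta X}\psi_s}\,ds\Bigr\rvert\lesssim\gamma+o(1).
\end{equation*}

Finally, by~\eqref{eqn:G} and Lemma~\ref{lem:stationary}, we may replace $\Phi_\eta$ by $e^{i\eta X}$ in the two remaining terms of~\eqref{eqn:three}. Let $f_\eta(v)=\ip{\psi_{v/\eta^2}}{e^{i\eta X}\psi_{v/\eta^2}}$, and note that $f_\eta(0)\to1$. Since $\gamma$ was arbitrary, we have shown that
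\begin{equation*}
 \sup_{0\leq v\leq1}\E\,\Bigl\lvert f_\eta(v)-1+\frac{\sigma^2}{2}\int_0^vf_\eta(v')\,dv'\Bigr\rvert\longrightarrow0.
\end{equation*}
Gronwall's inequality gives $\E\abs{f_\eta(1)-e^{-\sigma^2/2}}\to0$, and $\sigma^2/2=D\abs{k}^2$ by Lemma~\ref{lem:D}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:diffusion}]
Suppose first that $\psi_0$ has finite support. Proposition~\ref{prop:characteristic}, Fourier inversion and dominated convergence give~\eqref{eqn:clt} for Schwartz functions $\varphi$. Uniform approximation extends it to continuous functions of compact support. It then holds for all bounded continuous functions, because all the measures involved have total mass one. Since $U_t$ is unitary,~\eqref{eqn:clt} extends by density to every unit vector $\psi_0$.

To prove~\eqref{eqn:msd}, let $\varphi_R(y)=(\abs{y}^2-R)_+$. The function $\abs{y}^2-\varphi_R(y)$ is bounded and continuous. By~\eqref{eqn:clt}, it is therefore enough to show that
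\begin{equation}\label{eqn:tails}
 \lim_{R\to\infty}\limsup_{t\to\infty}\E\sum_x\varphi_R\Bigl(\frac{x}{\sqrt t}\Bigr)\abs{\psi_t(x)}^2=0.
\end{equation}
When $\psi_0=\delta_0$, Lemma~\ref{lem:D} and~\eqref{eqn:clt} show that the inner limit is the integral of $\varphi_R$ against the Gaussian, so~\eqref{eqn:tails} holds. The case $\psi_0=\delta_z$ follows from stationarity and the inequality $\varphi_R(y+y')\leq2\varphi_{R/4}(y)$, valid for $\abs{y'}^2\leq R/4$. For a general unit vector of finite support, we use
\begin{equation*}
 \abs{\psi_t(x)}^2\leq\sum_{z\in\operatorname{supp}\psi_0}\abs{(U_t\delta_z)(x)}^2.\qedhere
\end{equation*}
\end{proof}

\section{The diffusion constant for weak noise}\label{sec:weak}

It remains to prove Theorem~\ref{thm:weak}. Let $H=\Delta+V$ and $\abs{k}=1$. Constants in this section do not depend on $\varepsilon$.

The lower bound is contained in~\eqref{eqn:lower}. If $B=\varepsilon\Delta$, then $(c_1,c_2)=(0,\varepsilon^{-1})$, and we get $D\geq\varepsilon^2$. If $B=\varepsilon V$, then $(c_1,c_2)=(1,-\varepsilon^{-1})$, and we get
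\begin{equation*}
 D\geq\frac{\varepsilon^2}{(1+\varepsilon^2\norm{V}_\infty)^2}.
\end{equation*}

For the upper bound, we use~\eqref{eqn:loc} to construct a corrector for the noiseless model. The self-adjoint operators
\begin{equation*}
 \xi_t=e^{itH}Xe^{-itH}-X=\int_0^te^{s\partial_H}J\,ds
\end{equation*}
belong to $\cM$, and $\norm{\xi_t}_2^2=\E\norm{Xe^{-itH}\delta_0}^2$ is bounded by hypothesis. Their averages satisfy
\begin{equation*}
 \partial_H\Bigl(\frac1T\int_0^T\xi_t\,dt\Bigr)=\frac{\xi_T}{T}-J.
\end{equation*}
A weak limit point $\xi\in\cH$ of these averages is thus a self-adjoint kernel with $\partial_H\xi=-J$. Let $p_0$ be its entrywise real part, and put $P_0=X+p_0$. Since $J$ is imaginary, $\partial_HP_0=0$. The kernel $p_0$ does not depend on $\varepsilon$.

Pair~\eqref{eqn:even} with $p-p_0=P-P_0$. Using $\partial_HP_0=0$ and then~\eqref{eqn:odd}, we obtain
\begin{equation*}
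 \lambda\norm{u}_2^2+\tfrac12\norm{Z}_2^2=\lambda\ip{p}{p_0}+\tfrac12\ip{\partial_BP}{\partial_BP_0}.
\end{equation*}
We have $\norm{\partial_BP}_2\leq\norm{Z}_2$, and $\lambda\norm{p}_2\to0$ as $\lambda\to0$ with $\varepsilon$ fixed. Therefore
\begin{equation*}
 \sqrt{2D}=\sigma\leq\norm{\partial_BP_0}_2\leq\abs{b_1}\norm{J}_2+2\norm{B}_\infty\norm{p_0}_2\lesssim\varepsilon,
\end{equation*}
and Theorem~\ref{thm:weak} follows. \qed

\end{document}
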